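\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amsfonts, amsthm, amssymb}
\usepackage{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{remark}{Remark}
\newcommand{\Td}{\mathbb{T}^d}
\DeclareMathOperator{\dv}{div}

\title{Controlling Large Gravity-Capillary Water Waves By A Localized Pressure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\noindent \textbf{ABSTRACT.}\, We show that a pressure acting on an arbitrary open part of the free surface can make a periodic gravity-capillary wave follow any smooth volume preserving motion, up to a small error. The proof uses a Runge approximation property of the Dirichlet-to-Neumann operator. We also show that any two smooth states, of any size, can be joined exactly in any positive time under the geometric control condition. For a two-dimensional fluid this condition is automatic.

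\section{Introduction}

This paper concerns the control problem for water waves studied in \cite{ABH, Zhu}. It is a nonlinear version of the problem in \cite{Reid}, and a free boundary counterpart of the control problem for the Euler equations solved in \cite{Coron, Glass}.

An incompressible irrotational fluid of depth $0<b\leq\infty$ occupies
$$\Omega_\eta:=\{(x,y)\in\Td\times\mathbb{R}: -b<y<\eta(x)\},\qquad d\geq 1.$$
Its velocity potential $\phi_\psi$ is the harmonic function in $\Omega_\eta$ which equals $\psi$ on the surface and has zero normal derivative on the bottom (or is bounded, if $b=\infty$). The Dirichlet-to-Neumann operator is
$$G(\eta)\psi:=(\partial_y\phi_\psi-\nabla\eta\cdot\nabla_x\phi_\psi)|_{y=\eta}.$$
With gravity $g>0$, unit surface tension and an exterior pressure $P$, the motion is governed by
\begin{equation}\label{WW}
\left\{
\begin{aligned}
\partial_t\eta&=G(\eta)\psi\\
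\partial_t\psi&=-g\eta+H(\eta)+N(\eta,\psi)-P
\end{aligned}
\right.
\end{equation}
where
\begin{equation}\label{N}
H(\eta):=\dv\frac{\nabla\eta}{\sqrt{1+|\nabla\eta|^2}},\qquad
N(\eta,\psi):=\frac{(G(\eta)\psi+\nabla\eta\cdot\nabla\psi)^2}{2(1+|\nabla\eta|^2)}-\frac{|\nabla\psi|^2}{2}.
\end{equation}
The mean of $\eta$ is conserved, so we work with the set of states
$$\mathcal{X}:=\Big\{(\eta,\psi)\in C^\infty(\Td)\times C^\infty(\Td): \int_{\Td}\eta=0,\ \eta>-b\Big\}.$$
Adding a constant to $\psi$ changes neither the velocity field nor the equations.

We may only use pressures supported in a given open set $\omega\subset\Td$. Alazard, Baldi and Han-Kwan \cite{ABH} proved for $d=1$ that such a pressure can join any two \emph{sufficiently small} states. Zhu \cite{Zhu} extended this to all $d$ under a geometric condition on $\omega$. Both proofs are perturbative, and to our knowledge neither exact nor approximate controllability was known for large waves. We prove both, starting with the approximate statement.

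\begin{thm}\label{T1}
Suppose $\omega\subset\Td$ is open and nonempty, and $T,s,\rho>0$. Let $(\bar\eta,\bar\psi):[0,T]\to\mathcal{X}$ be smooth and satisfy $\partial_t\bar\eta=G(\bar\eta)\bar\psi$. Then there exist $P\in C^\infty_c((0,T)\times\omega)$ and $c\in\mathbb{R}$ such that the smooth solution of (\ref{WW}) starting from $(\bar\eta,\bar\psi)(0)$ exists on $[0,T]$ and
\begin{equation}\label{track}
\sup_{0\leq t\leq T}\|\eta(t)-\bar\eta(t)\|_{H^s}+\|\psi(T)-\bar\psi(T)-c\|_{H^s}<\rho.
\end{equation}
In particular, every state in $\mathcal{X}$ can be driven in time $T$ arbitrarily close to every other one, up to a constant in $\psi$.
\end{thm}

\begin{remark}
Any smooth motion $\bar\eta>-b$ with zero mean is allowed, since the equation $\partial_t\bar\eta=G(\bar\eta)\bar\psi$ can be solved for $\bar\psi$.

We use Runge approximation, as does the work of Li \cite{Li} on the fractional magnetic Calder\'on problem. There, Runge approximation brings two solutions close to functions with disjoint supports, so that the local term drops out of a bilinear identity and only the nonlocal term remains. A similar separation occurs in the quadratic form $N$. Away from the support of $h\in C^\infty_c(\omega)$ its local terms vanish, and
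$$N(\eta,h)=\frac{(G(\eta)h)^2}{2(1+|\nabla\eta|^2)}.$$
Runge approximation makes the right hand side close to any positive function. Two large opposite impulses in $\omega$ add $N(\eta,h)$ to $\psi$, and so they imitate an impulse acting on the whole surface.

The approximation property of nonlocal operators is due to \cite{DSV}, and its proof by duality is due to \cite{GSU}. The use of large controls to produce new directions from a quadratic term is also borrowed, see \cite{AS, GHM}. In particular our scaling appears in \cite{DN} for the Schr\"odinger equation. Impulsive potential flows and harmonic approximation were combined in \cite{GKS} to steer a rigid body in a perfect fluid.
\end{remark}

We next turn to exact controllability. The set $\omega$ satisfies the \emph{geometric control condition} if every geodesic of the flat torus $\Td$ meets it. For $d=1$ every nonempty open set does. Our second theorem removes, for smooth states, the smallness assumption of \cite{ABH, Zhu}.

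\begin{thm}\label{T2}
Suppose the open set $\omega$ satisfies the geometric control condition, $T>0$ and $s$ is sufficiently large. For any $(\eta_0,\psi_0),(\eta_1,\psi_1)\in\mathcal{X}$ there exist $P\in L^\infty(0,T;H^s)$ with $\mathrm{supp}\,P(t)\subset\omega$, a constant $c$ and a solution $(\eta,\psi)\in C([0,T];H^{s+1/2}\times H^s)$ of (\ref{WW}) such that
$$(\eta,\psi)(0)=(\eta_0,\psi_0),\qquad (\eta,\psi)(T)=(\eta_1,\psi_1+c).$$
\end{thm}

Section 2 fixes the notation and states the results we quote. In Section 3 we prove Theorem \ref{T1} from a Runge approximation property and an energy estimate which is explicit in the size of the velocity. In Section 4 we deduce Theorem \ref{T2} by time reversal and the small data theorem.

\section{Preliminaries}

We use the following conventions.
\begin{itemize}
\item $d,b,g$ are fixed, and $s_0$ is a fixed large number depending only on $d$.

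\item $z=(\eta,\psi)$, and (\ref{WW}) is abbreviated as $\partial_tz=F(z)-(0,P)$.

\item $T_a$ is the paradifferential operator with symbol $a$. We use its standard calculus \cite{Met}.

\item The vertical velocity, the horizontal velocity and the good unknown are
$$B:=\frac{G(\eta)\psi+\nabla\eta\cdot\nabla\psi}{1+|\nabla\eta|^2},\qquad V:=\nabla\psi-B\nabla\eta,\qquad U:=\psi-T_B\eta.$$
All three are linear in $\psi$.

\item Constants $C,C_s$ never depend on the small parameter $\epsilon$ or on the index $n$ of a sequence.
\end{itemize}

\subsection{Function Spaces}

States and pressures are real-valued. We write $\|\cdot\|_s$ for the norm of $H^s=H^s(\Td)$ and $(\cdot,\cdot)$ for the $L^2$ product. Convergence in $C^\infty$ means convergence in every $H^s$. For $R>0$ let
$$\mathcal{B}_R:=\{\eta\in C^\infty(\Td):\|\eta\|_{s_0}\leq R,\ b+\eta\geq 1/R\}.$$

As an intermediate tool we use \emph{generalized pressures}
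$$P=P_0+\sum_{j=1}^J\pi_j\delta_{t_j},\qquad P_0\in C^\infty([0,T]\times\Td),\quad \pi_j\in C^\infty(\Td),\quad 0<t_1<\dots<t_J<T.$$
We call $\pi_j$ an \emph{impulse}, and we set
$$|P|_s:=\int_0^T\|P_0\|_s\,dt+\sum_j\|\pi_j\|_s,\qquad Q(t):=\int_0^tP_0\,dt'+\sum_{t_j\leq t}\pi_j.$$
A \emph{solution} with pressure $P$ is a piecewise smooth, right continuous path in $\mathcal{X}$ which solves (\ref{WW}) with pressure $P_0$ between the times $t_j$ and satisfies
$$\eta(t_j)=\eta(t_j-),\qquad \psi(t_j)=\psi(t_j-)-\pi_j.$$
Equivalently, $w:=z+(0,Q)$ is continuous with values in $\mathcal{X}$ and
\begin{equation}\label{int}
w(t)=z(0)+\int_0^tF(w-(0,Q))\,dt'.
\end{equation}

To \emph{discretize} a smooth pressure $P$, divide $[0,T]$ into $n$ equal intervals $I_j$ and place the impulse $\int_{I_j}P\,dt$ at the midpoint of $I_j$. The resulting $P_n$ satisfies $|P_n|_s\leq|P|_s$ and $Q_n(T)=Q(T)$, and $Q_n\to Q$ in $C^\infty$ uniformly in $t$.

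\subsection{Known Results}

The first proposition collects standard facts, see \cite{La1, La2}.

\begin{prop}\label{DN}
For smooth $\eta>-b$, $G(\eta)$ is an elliptic pseudodifferential operator of order one which depends smoothly on $\eta$. It is symmetric and nonnegative, its kernel consists of the constants, and its range consists of the functions with zero mean. For $s\geq s_0$, the map $(\eta,\psi)\mapsto G(\eta)\psi$ is smooth from $\{\eta>-b\}\subset H^s\times H^s$ to $H^{s-1}$, and
\begin{equation}\label{shape}
d_\eta(G(\eta)\psi)\,\zeta=-G(\eta)(B\zeta)-\dv(V\zeta).
\end{equation}
For $\eta\in\mathcal{B}_R$ and $s\geq1$,
\begin{equation}\label{tame}
\|G(\eta)\psi\|_{s-1}\leq C(s,R)(\|\psi\|_s+\|\psi\|_{s_0}\|\eta\|_s),
\end{equation}
and the last term can be omitted if $s\leq s_0$.
\end{prop}

The next two propositions are the paradifferential reduction and the Cauchy theory of \cite{ABZ}, with the tame bounds and the persistence of regularity proved in \cite{PN}. These two papers are written on $\mathbb{R}^d$. The proofs are the same on $\Td$, where the reduction is also carried out in \cite{AM, ABH, Zhu}.

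\begin{prop}\label{para}
There are symbols $\lambda,\ell,p,q,\gamma$ of orders $1,2,\frac12,0,\frac32$ with the following properties. Each is a smooth function of $(\nabla\eta,\nabla^2\eta,\xi)$ for $\xi\neq0$, is a sum of at most two terms homogeneous in $\xi$, and has a positive principal part. Let $s\geq s_0$ and $\eta\in\mathcal{B}_R$.

(a) If $\|\psi\|_{s_0}\leq1$, then
\begin{align*}
G(\eta)\psi&=T_\lambda U-T_V\cdot\nabla\eta+f_1,\qquad H(\eta)=-T_\ell\eta+f_2,\\
N(\eta,\psi)&=-T_V\cdot\nabla\psi+T_BT_V\cdot\nabla\eta+T_BG(\eta)\psi+f_3
\end{align*}
where
$$\|f_1\|_{s+1/2}+\|f_2\|_s+\|f_3\|_s\leq C(s,R)(\|\eta\|_{s+1/2}+\|\psi\|_s).$$

(b) Let $\beta$ be the principal part of $\gamma$ raised to the power $2s/3$. The operators
$$T_pT_\lambda-T_\gamma T_q,\qquad T_qT_\ell-T_\gamma T_p,\qquad T_\gamma-T_\gamma^*,\qquad [T_\beta,T_\gamma]$$
have orders at most $0,\frac12,0,s$. Their norms are bounded in terms of $R$ and the Sobolev indices.
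\end{prop}

\begin{prop}\label{free}
For $P=0$ and any initial state in $\mathcal{X}$, (\ref{WW}) has a smooth solution on some time interval of positive length.
\end{prop}

The small data theorem, from \cite{ABH} for $d=1$ and from \cite{Zhu} for all $d$, is needed only in Section 4.

\begin{thm}\label{local}
Suppose $\omega$ satisfies the geometric control condition, $T>0$ and $s$ is sufficiently large. There is $\rho_0>0$ with the following property. If $z_0,z_1$ have norms less than $\rho_0$ in $H^{s+1/2}\times H^s$ and their first components have zero mean, then there are $P\in C([0,T];H^s)$ with $\mathrm{supp}\,P(t)\subset\omega$ and a solution $z\in C([0,T];H^{s+1/2}\times H^s)$ of (\ref{WW}) with $z(0)=z_0$, $z(T)=z_1$.
\end{thm}

\begin{remark}
Theorem \ref{local} allows states of finite regularity, while ours are smooth. We obtain no bound on the size of the pressure. Surface tension is essential in Proposition \ref{energy} below, and we make no claim about pure gravity waves.
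\end{remark}

\section{The Proof of Theorem 1.1}

We begin with the Runge approximation property and its consequence for $N$.

\begin{prop}\label{runge}
Suppose $\eta>-b$ is smooth and $\omega$ is open and nonempty.

(a) The space $\{G(\eta)h+k: h,k\in C^\infty_c(\omega)\}$ is dense in $C^\infty(\Td)$.

(b) For every strictly positive $f\in C^\infty(\Td)$ there are $h_n,k_n\in C^\infty_c(\omega)$ such that
$$N(\eta,h_n)+k_n\to f\quad\text{in }C^\infty.$$
\end{prop}

\begin{proof}
(a) By the Hahn--Banach theorem, it suffices to show that a distribution $\mu$ annihilating this space is zero. Green's formula gives the integral identity
$$\int_{\Td}v\,G(\eta)h=\int_{\Omega_\eta}\nabla\phi_v\cdot\nabla\phi_h=\int_{\Td}h\,G(\eta)v$$
for smooth $v,h$, so $\langle\mu,G(\eta)h\rangle=\langle G(\eta)\mu,h\rangle$ by continuity. Hence $\mu=G(\eta)\mu=0$ in $\omega$.

Let $\phi_\mu$ be the harmonic extension of the distribution $\mu$. By local elliptic regularity it is smooth up to the part of the surface above $\omega$, and its Cauchy data vanish there. Its extension by zero across this part is therefore harmonic and vanishes on an open set. Since $\Omega_\eta$ is connected, $\phi_\mu=0$, and so its trace $\mu$ is zero.

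(b) The function $\theta:=\sqrt{2f(1+|\nabla\eta|^2)}$ is smooth. By (a) there are $h_n,\tilde k_n\in C^\infty_c(\omega)$ with $G(\eta)h_n+\tilde k_n\to\theta$. Then
$$f_n:=\frac{(G(\eta)h_n+\tilde k_n)^2}{2(1+|\nabla\eta|^2)}\to f\quad\text{in }C^\infty.$$
Outside $\mathrm{supp}\,h_n\cup\mathrm{supp}\,\tilde k_n$ the local terms in (\ref{N}) vanish and $N(\eta,h_n)=f_n$. Thus $k_n:=f_n-N(\eta,h_n)$ belongs to $C^\infty_c(\omega)$.
\end{proof}

We will use velocities of size $\epsilon^{-1}$ during a time $\epsilon^2$. We therefore need an energy estimate whose growth rate is at most quadratic in
$$m:=\|\psi\|_{s_0}.$$
For $s\geq s_0$ define
$$E_s^2:=\|T_\beta T_p\eta\|_0^2+\|T_\beta T_qU\|_0^2+\|\eta\|_0^2+\|U\|_0^2.$$
If $\eta\in\mathcal{B}_R$, then $\|B\|_{W^{1,\infty}}+\|V\|_{W^{1,\infty}}\leq Cm$ by (\ref{tame}). This bound and the ellipticity of $\beta,p,q$ give
\begin{equation}\label{equiv}
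C^{-1}E_s\leq\|\eta\|_{s+1/2}+\|U\|_s\leq CE_s,\qquad \|\psi\|_s\leq\|U\|_s+Cm\|\eta\|_s
\end{equation}
with $C=C(s,R)$.

\begin{prop}\label{energy}
Suppose $z$ is a solution with generalized pressure $P$ and $\eta\in\mathcal{B}_R$ on $[0,t]$. For $s\geq s_0$ there is $C=C(s,R)$ such that
$$E_s(t)\leq(E_s(0)+C|P|_s)\exp\Big(C\int_0^t(1+m)^2\,dt'+C|P|_{s_0}\Big).$$
\end{prop}

\begin{proof}
Define $f_1,f_2,f_3$ for all $\psi$ by the identities in Proposition \ref{para}(a). Then $f_1$ is linear in $\psi$, $f_2$ is independent of $\psi$ and $f_3$ is quadratic in $\psi$. Apply the bound of that proposition to $\psi/m$ (if $m\neq0$) and to $0$. With (\ref{equiv}) we obtain
$$\|f_1\|_{s+1/2}\leq C(1+m)E_s,\qquad\|f_2\|_s\leq CE_s,\qquad\|f_3\|_s\leq Cm(1+m)E_s.$$
Between the impulses $\partial_tU=\partial_t\psi-T_BG(\eta)\psi-T_{\partial_tB}\eta$, so
\begin{equation}\label{parasys}
\left\{
\begin{aligned}
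(\partial_t+T_V\cdot\nabla)\eta-T_\lambda U&=f_1\\
(\partial_t+T_V\cdot\nabla)U+T_\ell\eta&=f_4
\end{aligned}
\right.
\end{equation}
where
$$f_4:=[T_B,T_V\cdot\nabla]\eta-T_{\partial_tB}\eta-g\eta+f_2+f_3-P_0.$$
The commutator has order zero and norm at most $C\|B\|_{W^{1,\infty}}\|V\|_{W^{1,\infty}}\leq Cm^2$. By (\ref{WW}) and (\ref{tame}),
$$\|\partial_t\eta\|_{s_0-1}\leq Cm,\qquad\|\partial_t\psi\|_{s_0-2}\leq C(1+m^2)+\|P_0\|_{s_0}.$$
Differentiating the definition of $B$ and using (\ref{shape}), we get $\|\partial_tB\|_{L^\infty}\leq C(1+m^2+\|P_0\|_{s_0})$. Therefore
$$\|f_1\|_{s+1/2}+\|f_4\|_s\leq CA,\qquad A:=\big((1+m)^2+\|P_0\|_{s_0}\big)E_s+\|P_0\|_s.$$

Let $\Phi_1:=T_\beta T_p\eta$ and $\Phi_2:=T_\beta T_qU$. The symbols $\beta,p,q$ depend on $\eta$ only. Hence the commutators of $\partial_t+T_V\cdot\nabla$ with $T_\beta T_p$ and $T_\beta T_q$ have orders $s+\frac12$ and $s$, with norms at most $Cm$. By Proposition \ref{para}(b) and (\ref{parasys}),
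$$\|(\partial_t+T_V\cdot\nabla)\Phi_1-T_\gamma\Phi_2\|_0+\|(\partial_t+T_V\cdot\nabla)\Phi_2+T_\gamma\Phi_1\|_0\leq CA.$$
Take the $L^2$ products of these two expressions with $\Phi_1$ and $\Phi_2$ and add the real parts. The operators $T_\gamma-T_\gamma^*$ and $T_V\cdot\nabla+(T_V\cdot\nabla)^*$ are bounded on $L^2$, with norms at most $C$ and $Cm$. Also $\|\partial_t\eta\|_0+\|\partial_tU\|_0\leq CA$ by (\ref{parasys}). Thus
$$\frac{d}{dt}E_s^2\leq CAE_s.$$

At the time $t_j$, $\eta$ and the symbols do not change, while $U$ changes by $-\pi_j+T_{B_j}\eta$. Here $B_j$ is the function $B$ associated with $(\eta,\pi_j)$. Hence
$$E_s(t_j)\leq(1+C\|\pi_j\|_{s_0})E_s(t_j-)+C\|\pi_j\|_s.$$
Gronwall's inequality completes the proof.
\end{proof}

The next two propositions give the Cauchy theory for generalized pressures.

\begin{prop}\label{cauchy}
For every generalized pressure and every initial state in $\mathcal{X}$ there is a unique maximal solution. It can be continued as long as $\eta$ stays in some $\mathcal{B}_R$ and $m$ stays bounded.
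\end{prop}

\begin{proof}
For uniqueness it suffices to consider two solutions $z,z'$ on a compact interval without impulses. Let $B,V$ and $G=G(\eta)$ refer to $z$, and set
$$\zeta:=\eta'-\eta,\qquad u:=\psi'-\psi-B\zeta.$$
The derivative of $-H$ at $\eta$ is $L=-\dv(M\nabla\cdot)$, where $M$ is a smooth positive definite matrix. By (\ref{shape}) and Taylor's formula,
$$\partial_t\zeta+\dv(V\zeta)-Gu=r_1,\qquad \partial_tu+V\cdot\nabla u+(g+\partial_tB+V\cdot\nabla B)\zeta+L\zeta=r_2$$
with remainders quadratic in $z'-z$. Both solutions are smooth, so interpolation gives
$$\|r_1\|_1+\|r_2\|_1\leq C\|z'-z\|_{s_0}^2\leq C\|z'-z\|_0\|z'-z\|_{2s_0}\leq C\|z'-z\|_0.$$
The quantity
$$e:=(L\zeta,\zeta)+\|\zeta\|_0^2+(Gu,u)+(u,1)^2$$
is equivalent to $\|\zeta\|_1^2+\|u\|_{1/2}^2$. In $de/dt$ the two terms $\pm2(L\zeta,Gu)$ cancel. The term $(L\zeta,\dv(V\zeta))$ is $O(e)$ after an integration by parts. The terms $(Gu,V\cdot\nabla u)$ and $((\partial_tG)u,u)$ are $O(e)$, because the symmetric part of $G\,V\cdot\nabla$ and the operator $\partial_tG$ have order one. The other terms are bounded directly. Thus $de/dt\leq Ce$, and uniqueness follows.

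Suppose $\eta\in\mathcal{B}_R$ and $m$ is bounded on $[0,t_*)$. By Proposition \ref{energy} and (\ref{equiv}), $z$ is bounded in every $H^s$. By (\ref{int}), $w$ is Lipschitz in every $H^s$ and has a limit in $\mathcal{X}$ at $t_*$. So the continuation statement follows from local existence. When $P_0=0$, local existence is Proposition \ref{free}.

It remains to prove local existence for a smooth pressure $P$. Let $z_n$ be the solutions with the discretized pressures $P_n$, and fix a small $r>0$. As long as $\|w_n(t)-z(0)\|_{s_0}\leq r$, Proposition \ref{energy} gives $\|w_n\|_s+\|\partial_tw_n\|_s\leq C_s$ for every $s$. These bounds therefore hold up to the time $\min(T,r/C_{s_0})$. By the Arzel\`a--Ascoli theorem a subsequence of $w_n$ converges uniformly in every $H^s$, and the limit solves (\ref{int}).
\end{proof}

\begin{prop}\label{stab}
Let $z$ be a solution on $[0,T]$ with generalized pressure $P$. Suppose that $z_n(0)\to z(0)$ in $C^\infty$, that $\sup_n|P_n|_s<\infty$ for every $s$, and that $Q_n(t)\to Q(t)$ in $C^\infty$ for almost every $t$. Then for large $n$ the solution $z_n$ with pressure $P_n$ exists on $[0,T]$, and $w_n\to w$ in $C([0,T];H^s)$ for every $s$.
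\end{prop}

\begin{proof}
Choose $r,R>0$ such that $\|\eta'-\eta(t)\|_{s_0}\leq r$ implies $\eta'\in\mathcal{B}_R$, for all $t$ and all smooth $\eta'$. For large $n$ let $T_n\leq T$ be the largest time such that $z_n$ exists and $\|w_n-w\|_{s_0}\leq r$ on $[0,T_n]$. By Proposition \ref{cauchy}, either $T_n=T$ or equality holds at $T_n$. By Proposition \ref{energy}, $w_n$ and $\partial_tw_n$ are bounded in every $H^s$ on $[0,T_n]$, uniformly in $n$.

Extend $w_n$ as a constant after $T_n$. Every subsequence has a further subsequence along which $T_n\to T_*$ and $w_n\to w_*$ in every $C([0,T];H^s)$. By dominated convergence $w_*$ solves (\ref{int}) on $[0,T_*]$, so $w_*=w$ there by uniqueness. Hence $\|w_n(T_n)-w(T_n)\|_{s_0}\to0$, which forces $T_n=T$ for large $n$ in this subsequence. As the first subsequence was arbitrary, the proposition follows.
\end{proof}

We now compute the effect of two large opposite impulses.

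\begin{prop}\label{kick}
Let $(\eta_*,\psi_*)\in\mathcal{X}$ and $h\in C^\infty(\Td)$. For small $\epsilon>0$, the solution with $P=0$ starting from $(\eta_*,\psi_*+\epsilon^{-1}h)$ exists on $[0,\epsilon^2]$, and for every $s$
$$\sup_{0\leq t\leq\epsilon^2}\|\eta(t)-\eta_*\|_s+\|\psi(\epsilon^2)-\epsilon^{-1}h-\psi_*-N(\eta_*,h)\|_s\leq C_s\epsilon.$$
Here $C_s$ depends on $\eta_*,\psi_*$ and $h$.
\end{prop}

\begin{proof}
Choose $r,R>0$ such that $\|\eta-\eta_*\|_{s_0}\leq r$ implies $\eta\in\mathcal{B}_R$. Let $t_\epsilon\leq\epsilon^2$ be the largest time up to which the solution exists and
\begin{equation}\label{boot}
\|\eta-\eta_*\|_{s_0}+\|\epsilon\psi-h\|_{s_0}\leq r.
\end{equation}
All estimates below hold on $[0,t_\epsilon]$ and for every $s\geq s_0$.

We have $m\leq C\epsilon^{-1}$, so $\int_0^{t_\epsilon}(1+m)^2dt\leq C$. Also $E_s(0)\leq C_s\epsilon^{-1}$. Proposition \ref{energy} gives
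$$\|\eta\|_s+\|U\|_s\leq C_s\epsilon^{-1}.$$
By (\ref{tame}) and (\ref{equiv}),
\begin{equation}\label{twice}
\|\psi\|_s+\|\partial_t\eta\|_{s-1}\leq C_s(\|U\|_s+m\|\eta\|_s)\leq C_s\epsilon^{-1}(1+\|\eta\|_s).
\end{equation}
The right hand side is at most $C_s\epsilon^{-2}$. Since $t_\epsilon\leq\epsilon^2$ and $s$ is arbitrary, integration in time gives $\|\eta\|_s\leq C_s$. Using (\ref{twice}) again, we find $\|\psi\|_s+\|\partial_t\eta\|_s\leq C_s\epsilon^{-1}$. Since $N$ is quadratic in $\psi$, (\ref{WW}) now gives $\|\partial_t\psi\|_s\leq C_s\epsilon^{-2}$. Another integration yields
\begin{equation}\label{close}
\|\eta-\eta_*\|_s+\|\epsilon\psi-h\|_s\leq C_s\epsilon.
\end{equation}
For small $\epsilon$ this makes (\ref{boot}) strict, so $t_\epsilon=\epsilon^2$ by Proposition \ref{cauchy}. Finally,
$$\psi(\epsilon^2)-\epsilon^{-1}h-\psi_*=\int_0^{\epsilon^2}(H(\eta)-g\eta)\,dt+\frac1{\epsilon^2}\int_0^{\epsilon^2}N(\eta,\epsilon\psi)\,dt,$$
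and by (\ref{close}) this equals $N(\eta_*,h)+O(\epsilon)$ in every $H^s$.
\end{proof}

With these tools we can prove Theorem \ref{T1}.

\begin{proof}
All solutions on $[0,T]$ below start from $\bar z(0)=(\bar\eta,\bar\psi)(0)$. We compare them by
$$D(z,z'):=\sup_{0\leq t\leq T}\|\eta(t)-\eta'(t)\|_s+\|\psi(T)-\psi'(T)\|_s.$$

\emph{Step 1: a pressure on the whole surface.} The path $\bar z$ solves (\ref{WW}) with the smooth pressure
$$\bar P:=-g\bar\eta+H(\bar\eta)+N(\bar\eta,\bar\psi)-\partial_t\bar\psi.$$
Replacing $\bar\psi$ by $\bar\psi+c_0t$ replaces $\bar P$ by $\bar P-c_0$, and only affects the constant in (\ref{track}). So we may assume $\bar P<0$ on $[0,T]\times\Td$. Discretize $\bar P$ and apply Proposition \ref{stab}. We obtain a solution $z^{(0)}$ with $D(z^{(0)},\bar z)<\rho/3$, whose pressure consists of finitely many strictly negative impulses. Let $J$ be their number.

\emph{Step 2: moving one impulse into $\omega$.} Let $z$ be a solution on $[0,T]$ whose pressure consists of impulses only, and let $\pi\delta_\tau$ be one of them with $\pi<0$. We claim that it can be replaced by two impulses in $C^\infty_c(\omega)$, keeping all the others, with an arbitrarily small change of the solution as measured by $D$.

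Let $(\eta_*,\psi_*):=z(\tau-)$, and choose $\tau'\in(\tau,T)$ with no impulse in $(\tau,\tau']$. By Proposition \ref{runge}(b) there are $h_n,k_n\in C^\infty_c(\omega)$ with
$$N(\eta_*,h_n)+k_n\to-\pi\quad\text{in }C^\infty.$$
For each $n$ choose $\epsilon_n<1/n$ so small that $\tau+\epsilon_n^2<\tau'$ and that Proposition \ref{kick} applies to $h_n$ with an error at most $1/n$ in $H^n$. Replace $\pi\delta_\tau$ by
$$-\epsilon_n^{-1}h_n\,\delta_\tau+(\epsilon_n^{-1}h_n-k_n)\,\delta_{\tau+\epsilon_n^2},$$
and let $z_n$ be the new solution.

Before $\tau$ we have $z_n=z$. On $[\tau,\tau+\epsilon_n^2]$ the solution $z_n$ exists, and both $\eta_n$ and $\eta$ tend to $\eta_*$ in $C^\infty$, uniformly in time. Moreover
$$z_n(\tau+\epsilon_n^2)=(\eta_*,\psi_*+N(\eta_*,h_n)+k_n)+o(1)\to(\eta_*,\psi_*-\pi)=z(\tau)\quad\text{in }C^\infty.$$
The unforced equation is invariant under time translation, and $z$ is uniformly continuous on $[\tau,\tau']$. So Proposition \ref{stab} with zero pressure shows that, for large $n$, $z_n$ exists up to $\tau'$ and $z_n-z\to0$ in $C^\infty$ uniformly on $[\tau+\epsilon_n^2,\tau']$. On $[\tau',T]$ the two pressures agree, and Proposition \ref{stab} applies again. Thus $D(z_n,z)\to0$, which proves the claim.

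Apply the claim $J$ times, each time with an error less than $\rho/(3J)$. We obtain a solution $z^{(J)}$ with $D(z^{(J)},\bar z)<2\rho/3$ and with pressure $\sum_j\pi_j\delta_{t_j}$, where every $\pi_j\in C^\infty_c(\omega)$.

\emph{Step 3: smoothing in time.} Take $0\leq\varphi\in C^\infty_c(\mathbb{R})$ with integral one and set
$$P_n(t,x):=\sum_jn\varphi(n(t-t_j))\pi_j(x).$$
For large $n$, $P_n\in C^\infty_c((0,T)\times\omega)$ and $|P_n|_s\leq\sum_j\|\pi_j\|_s$. For each $t\notin\{t_j\}$, including $t=T$, we have $Q_n(t)=\sum_{t_j\leq t}\pi_j$ when $n$ is large. By Proposition \ref{stab}, the solution with pressure $P_n$ exists on $[0,T]$ for large $n$ and is within $\rho/3$ of $z^{(J)}$. This proves (\ref{track}).

\emph{Step 4: joining two states.} Let $(\eta_0,\psi_0),(\eta_1,\psi_1)\in\mathcal{X}$ and set
$$\bar\eta(t):=\chi(t)\big(\eta_0+tG(\eta_0)\psi_0\big)+\chi(T-t)\big(\eta_1+(t-T)G(\eta_1)\psi_1\big).$$
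Here $0\leq\chi\leq1$ is smooth, equals one near $0$ and has a sufficiently small support. Then $\bar\eta$ has zero mean and $\bar\eta>-b$. Let $\bar\psi(t)$ be the solution of $G(\bar\eta)\bar\psi=\partial_t\bar\eta$ with the same mean as $\psi_0$. By Proposition \ref{DN} it is smooth in $(t,x)$, $\bar\psi(0)=\psi_0$, and $\bar\psi(T)-\psi_1$ is constant. Applying (\ref{track}) to this path gives the last assertion.
\end{proof}

\section{The Proof of Theorem 1.2}

We use Theorem \ref{T1} at both ends of the time interval and Theorem \ref{local} in the middle.

\begin{proof}
Let $\rho_0$ be given by Theorem \ref{local} for the time $T/3$. Call a state \emph{small} if its norm in $H^{s+1/2}\times H^s$ is less than $\rho_0$.

Apply Theorem \ref{T1} with the index $s+1$ and the target $(0,0)$. It gives a smooth solution $z^-$ on $[0,T/3]$, with pressure supported in $\omega$, such that
$$z^-(0)=(\eta_0,\psi_0),\qquad z^-(T/3)=a^-+(0,c^-)$$
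where $a^-\in\mathcal{X}$ is small and $c^-$ is a constant.

In the same way we obtain a solution $(\tilde\eta,\tilde\psi)$ on $[0,T/3]$, with pressure $\tilde P$ supported in $\omega$, which starts from $(\eta_1,-\psi_1)$ and ends at a small state up to a constant in $\tilde\psi$. Since $G(\eta)\psi$ is odd and $N(\eta,\psi)$ is even in $\psi$,
$$z^+(t):=(\tilde\eta(T-t),-\tilde\psi(T-t))$$
solves (\ref{WW}) on $[2T/3,T]$ with the pressure $\tilde P(T-t)$. It satisfies
$$z^+(2T/3)=a^++(0,c^+),\qquad z^+(T)=(\eta_1,\psi_1)$$
where $a^+\in\mathcal{X}$ is small and $c^+$ is a constant.

By Theorem \ref{local} there is a solution $z^0$ on $[T/3,2T/3]$ joining $a^-$ to $a^+$, whose pressure is continuous with values in $H^s$ and supported in $\omega$. Define
$$z:=\left\{
\begin{aligned}
&z^-&&\text{on }[0,T/3]\\
&z^0+(0,c^-)&&\text{on }[T/3,2T/3]\\
&z^++(0,c^--c^+)&&\text{on }[2T/3,T].
\end{aligned}
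\right.$$
The pieces agree at $T/3$ and $2T/3$. Hence $z\in C([0,T];H^{s+1/2}\times H^s)$ solves (\ref{WW}) with a pressure in $L^\infty(0,T;H^s)$ supported in $\omega$. It starts from $(\eta_0,\psi_0)$ and ends at $(\eta_1,\psi_1+c^--c^+)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} A. Agrachev and A. Sarychev. Navier--Stokes equations: controllability by means of low modes forcing. \emph{J. Math. Fluid Mech.} 7, 2005.

\bibitem{ABH} T. Alazard, P. Baldi and D. Han-Kwan. Control of water waves. \emph{J. Eur. Math. Soc.} 20, 2018.

\bibitem{ABZ} T. Alazard, N. Burq and C. Zuily. On the water-wave equations with surface tension. \emph{Duke Math. J.} 158, 2011.

\bibitem{AM} T. Alazard and G. M\'etivier. Paralinearization of the Dirichlet to Neumann operator, and regularity of three-dimensional water waves. \emph{Comm. Partial Differential Equations} 34, 2009.

\bibitem{Coron} J.-M. Coron. On the controllability of 2-D incompressible perfect fluids. \emph{J. Math. Pures Appl.} 75, 1996.

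\bibitem{PN} T. de Poyferr\'e and Q.-H. Nguyen. A paradifferential reduction for the gravity-capillary waves system at low regularity and applications. \emph{Bull. Soc. Math. France} 145, 2017.

\bibitem{DSV} S. Dipierro, O. Savin and E. Valdinoci. All functions are locally $s$-harmonic up to a small error. \emph{J. Eur. Math. Soc.} 19, 2017.

\bibitem{DN} A. Duca and V. Nersesyan. Bilinear control and growth of Sobolev norms for the nonlinear Schr\"odinger equation. \emph{J. Eur. Math. Soc.} 27, 2025.

\bibitem{GSU} T. Ghosh, M. Salo and G. Uhlmann. The Calder\'on problem for the fractional Schr\"odinger equation. \emph{Anal. PDE} 13, 2020.

\bibitem{Glass} O. Glass. Exact boundary controllability of 3-D Euler equation. \emph{ESAIM Control Optim. Calc. Var.} 5, 2000.

\bibitem{GKS} O. Glass, J. J. Kolumb\'an and F. Sueur. External boundary control of the motion of a rigid body immersed in a perfect two-dimensional fluid. \emph{Anal. PDE} 13, 2020.

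\bibitem{GHM} N. Glatt-Holtz, D. Herzog and J. Mattingly. Scaling and saturation in infinite-dimensional control problems with applications to stochastic partial differential equations. \emph{Ann. PDE} 4, 2018.

\bibitem{La1} D. Lannes. Well-posedness of the water-waves equations. \emph{J. Amer. Math. Soc.} 18, 2005.

\bibitem{La2} D. Lannes. \emph{The Water Waves Problem: Mathematical Analysis and Asymptotics}. American Mathematical Society, 2013.

\bibitem{Li} L. Li. Determining the magnetic potential in the fractional magnetic Calder\'on problem. \emph{Comm. Partial Differential Equations} 46, 2021.

\bibitem{Met} G. M\'etivier. \emph{Para-differential Calculus and Applications to the Cauchy Problem for Nonlinear Systems}. Edizioni della Normale, 2008.

\bibitem{Reid} R. M. Reid. Control time for gravity-capillary waves on water. \emph{SIAM J. Control Optim.} 33, 1995.

\bibitem{Zhu} H. Zhu. Control of three dimensional water waves. \emph{Arch. Ration. Mech. Anal.} 236, 2020.

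\end{thebibliography}
\end{document}
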